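\documentclass[notitlepage,leqno,10pt]{article}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}\,}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newenvironment{pfn}[1]{\noindent{\sc Proof of #1}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{df}[lem]{Definition}

\title{The infimum of the Weyl energy and the range \\
of the total $Q$-curvature on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent {\sc abstract}. We show that on every closed four-manifold the infimum of $\int |W|^2$ equals $48\pi^2|\tau|$, where $\tau$ is the signature (zero in the non-orientable case). In particular the infimum vanishes on $S^2\times S^2$, which disproves a conjecture of O.~Kobayashi. The main step is the invariance of the infimum under surgery along tori. As a consequence we determine the range of the total $Q$-curvature on each closed four-manifold, and we find that metrics of constant positive $Q$-curvature exist precisely when $2\chi>3|\tau|$.

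\begin{center}
\bigskip
{\it Key Words:} Weyl functional, $Q$-curvature, Conformal geometry, Surgery

\bigskip
{\bf AMS subject classification: 53C18, 53C21, 57R65, 58E11}
\end{center}

\section{Introduction}

\noindent Let $M$ be a smooth, closed and connected four-manifold. The {\em $Q$-curvature} and the {\em Paneitz operator} of a metric $g$ on $M$ are
$$
 Q_g=-\frac1{12}\left(\Delta_g R_g-R_g^2+3|Ric_g|^2\right);\qquad
 P_gu=\Delta_g^2u-\mathrm{div}\left(\Big(\frac23R_g\,g-2Ric_g\Big)\nabla u\right).
$$
For $\tilde g=e^{2w}g$ they satisfy
\begin{equation}\label{eq:conf}
 P_{\tilde g}=e^{-4w}P_g;\qquad\qquad P_gw+2Q_g=2Q_{\tilde g}e^{4w}.
\end{equation}
Hence $k_P(g)=\int_MQ_g\,dV_g$ depends only on the conformal class of $g$. So does the {\em Weyl energy} $\W(g)=\int_M|W_g|^2dV_g$, where $|W|^2=W_{ijkl}W^{ijkl}$. The two are related by the Gauss--Bonnet--Chern formula
\begin{equation}\label{eq:gb}
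 k_P(g)=4\pi^2\chi(M)-\frac18\,\W(g).
\end{equation}

Much of four-dimensional conformal geometry is organized by the size of $k_P$. In a class of positive Yamabe type one has $k_P\le8\pi^2$, see \cite{g2}. If moreover $k_P>0$, the class contains a metric of positive Ricci curvature, and if $k_P>\frac18\W$, then $M$ is diffeomorphic to $S^4$ or $\RP^4$, see \cite{cgy1}, \cite{cgy2}. Conformal metrics of constant $Q$-curvature were found by Chang and Yang \cite{cy} when $k_P<8\pi^2$ and $P_g$ is positive. Malchiodi \cite{m} proved compactness of solutions when the kernel of $P_g$ is trivial and $k_P$ is not a positive multiple of $8\pi^2$. This led to the following existence result.

\begin{thm}\label{th:dm} {\rm (Djadli--Malchiodi, \cite{dm})}
If $\ker P_g=\{constants\}$ and $k_P(g)\neq8k\pi^2$ for $k=1,2,\dots$, then $g$ is conformal to a metric of constant $Q$-curvature.
\end{thm}

\noindent All these results take the value of $k_P$ as given. Unlike the total curvature of a surface, it is not fixed by the topology, and one would like to know which values occur on a given manifold. By \eqref{eq:gb} this leads to the invariant
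$$
 \nu(M)=\inf_g\W(g),
$$
introduced, up to normalization, by O.~Kobayashi \cite{ko}. If $M$ is oriented and has signature $\tau(M)$, then
\begin{equation}\label{eq:sig}
 \int_M\left(|W_g^+|^2-|W_g^-|^2\right)dV_g=48\pi^2\tau(M).
\end{equation}
Thus $\W(g)\ge48\pi^2|\tau(M)|$, with equality exactly when $g$ is {\em half conformally flat}, that is, when $W^+_g\equiv0$ or $W^-_g\equiv0$. For non-orientable $M$ we set $\tau(M)=0$, and half conformally flat then means $W_g\equiv0$.

Many manifolds carry no such metric. The simplest is $S^2\times S^2$, by Kuiper's theorem \cite{ku}. Kobayashi conjectured that there the Einstein product metric is a minimizer, so that $\nu(S^2\times S^2)=\frac{256}3\pi^2$. The strongest evidence is a theorem of Gursky \cite{g1}: if $b^+(M)>0$ and the Yamabe constant of $g$ is non-negative, then
\begin{equation}\label{eq:gur}
 \int_M|W^+_g|^2dV_g\ge\frac{16\pi^2}3\,\big(2\chi(M)+3\tau(M)\big).
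\end{equation}
On del Pezzo surfaces LeBrun \cite{l2} proved \eqref{eq:gur} also for conformal classes of symplectic type, and he asked whether it holds there for all classes.

In the other direction, small energy has been obtained after taking connected sums. Taubes \cite{ta} showed that $M\#m\overline{\CP}^2$ is half conformally flat for $M$ oriented and $m$ large. Kapovich \cite{ka} showed that each spin four-manifold is a connected summand of a conformally flat one. LeBrun \cite{l3} showed that \eqref{eq:gur} fails for some metrics on the connected sum of sufficiently many copies of $S^2\times S^2$. See also \cite{mm} for the Weyl energy of connected sums. To our knowledge, the conjecture on $S^2\times S^2$ itself has remained open.

\medskip

\noindent We compute $\nu$ for all closed four-manifolds.

\begin{thm}\label{th:main}
For every closed connected four-manifold $M$ one has $\nu(M)=48\pi^2|\tau(M)|$.
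\end{thm}

\noindent Combining this with \eqref{eq:sig}, we immediately get the following.

\begin{cor}\label{c:kob}
The absolute minimizers of $\W$ on $M$, if any, are the half conformally flat metrics. If $M$ is oriented and $\tau(M)\le0$, then $\inf_g\int_M|W_g^+|^2dV_g=0$. In particular $\nu(S^2\times S^2)=0$, and on every del Pezzo surface other than $\CP^2$ there are metrics violating \eqref{eq:gur}.
\end{cor}

\noindent We now return to the $Q$-curvature, and set
$$
 \kappa(M)=4\pi^2\chi(M)-6\pi^2|\tau(M)|.
$$

\begin{thm}\label{th:range}
Every metric on $M$ has $k_P\le\kappa(M)$, with equality exactly for the half conformally flat ones. For every $\kappa<\kappa(M)$ there is a metric $g$ on $M$ with $k_P(g)=\kappa$ and $\ker P_g=\{constants\}$. If in addition $\kappa\ne8k\pi^2$ for $k=1,2,\dots$, then $M$ carries a metric of unit volume with $Q\equiv\kappa$.
\end{thm}

\noindent Thus the regime $k_P>8\pi^2$ studied in \cite{m} and \cite{dm} occurs on $M$ if and only if $2\chi(M)-3|\tau(M)|>4$. For instance, it occurs on $S^2\times S^2$.

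On a closed surface, Kazdan and Warner \cite{kw} proved that a function is the Gauss curvature of some metric if and only if it satisfies the sign condition imposed by the Euler characteristic. Our last result is the four-dimensional counterpart, in which the role of $\chi$ is played by $2\chi-3|\tau|$. For earlier results on prescribing $Q$ by non-conformal deformations, see \cite{ly}.

\begin{thm}\label{th:kw}
Let $f\in C^\infty(M)$, $f\not\equiv0$. Then $f$ is the $Q$-curvature of some metric on $M$ if and only if $f$ is negative somewhere or $2\chi(M)>3|\tau(M)|$. In particular, $M$ admits a metric of constant positive $Q$-curvature if and only if $2\chi(M)>3|\tau(M)|$.
\end{thm}

\noindent The proof of Theorem \ref{th:main} rests on showing that $\nu$ does not change under surgery along an embedded torus $T$. Since $T$ has codimension two, a logarithmic cut-off makes any metric flat near $T$ at an arbitrarily small cost in $\W$. A punctured neighborhood of $T$ then becomes conformal to the product of a hyperbolic three-dimensional cusp with a circle, and the rest of $M$ is attached far down the cusp. We can therefore replace a thin tube around $T$ by $N\times S^1$, where $N$ is a hyperbolic link complement having that cusp. This costs nothing, because $N\times S^1$ is conformally flat. The remaining cusps of $N$ give ends which can be closed, in any way we like, at an arbitrarily small cost. Finally, torus surgeries connect $M$ to a connected sum of half conformally flat manifolds.

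Several ingredients are known. The conformal equivalence of $\R^4\setminus\R^2$ with $\mathbb{H}^3\times S^1$ is classical, and underlies the construction in \cite{l1}. Closing the ends is an instance of the collapsing of Cheeger and Gromov \cite{cg}. The use of Dehn fillings was suggested by the work of Anderson \cite{an} on Einstein metrics and by the examples of Ivan\v{s}i\'c \cite{iv}. The topological step is due to Iwase \cite{iw} and to Baykur and Sunukjian \cite{bs}, and we include a proof of the version we need. Conformally flat manifolds were already used to lower the Weyl energy in \cite{l3}. The new point is the surgery invariance, Proposition \ref{p:surg}.

Section \ref{s:pr} collects notation and the results we quote. Section \ref{s:surg}, which contains the main construction, proves the surgery invariance. Theorem \ref{th:main} is deduced in Section \ref{s:main}. In Section \ref{s:Q} we prove Theorems \ref{th:range} and \ref{th:kw} by perturbation arguments.

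\begin{rem}
By \eqref{eq:gur}, the almost minimizing metrics on $S^2\times S^2$ have negative Yamabe constant. Our method says nothing about the infimum of $\W$ among classes of positive Yamabe type. It also does not decide on which manifolds $\nu$ is attained.
\end{rem}

\section{Notation and preliminaries}\label{s:pr}

We write $D_\rho\subset\R^2$ for the closed disc of radius $\rho$, with polar coordinates $(r,\theta)$, and $\T^2$ for the standard torus. The curvature tensor is denoted by $Rm$, so that $|W|\le|Rm|$. The constant $C$ may change from line to line. We fix a smooth function $\beta:\R\to[0,1]$ with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$.

\begin{df}
Let $T\subset M$ be an embedded torus with trivial normal bundle. A {\em torus surgery} along $T$ consists in removing the interior of a tubular neighborhood $T\times D_1$ and gluing in $\T^2\times D_1$ by any diffeomorphism of the boundaries. We write $M\sim M'$ if $M'$ is obtained from $M$, up to diffeomorphism, by finitely many torus surgeries.
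\end{df}

\noindent The inverse of a torus surgery is again one, so $\sim$ is an equivalence relation. It preserves the Euler characteristic.

If $(T,g_T)$ is a flat torus, the metric $r^{-2}(g_T+dr^2)$ on $T\times[\rho,\infty)$ is hyperbolic. We call it a {\em cusp}. The identity
\begin{equation}\label{eq:cusp}
 \frac{g_T+dr^2}{r^2}+d\theta^2=\frac1{r^2}\left(g_T+dr^2+r^2d\theta^2\right)
\end{equation}
shows that the product of a hyperbolic three-manifold with a circle is locally conformally flat. The same is true of the product of two surfaces of curvatures $1$ and $-1$.

We will use the following standard facts.

\begin{itemize}
\item[(F1)] The alternating chain link with three components in $S^3$, any two of which form a Hopf link, has a complement with a complete hyperbolic metric of finite volume (\cite{thu}, \cite{mp}). Such a manifold is the union of a compact core and of finitely many disjoint cusps.
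\item[(F2)] There is a closed oriented hyperbolic four-manifold $X_0$ with $\chi(X_0)=26$ (\cite{da}).
\item[(F3)] Every diffeomorphism of the three-torus is isotopic to a linear one (\cite{wa}).
\item[(F4)] Closed oriented four-manifolds with equal signatures are oriented cobordant. The unoriented cobordism group in dimension four is $\mathbb{Z}_2^2$, with basis $\RP^4$ and $\RP^2\times\RP^2$. The parity of $\chi$ is a cobordism invariant (\cite{th}).
\item[(F5)] If $f,h\in C^0(M)$ and $\min f\le h\le\max f$, then $h$ is an $L^2$ limit of functions $f\circ\psi$, with $\psi$ a diffeomorphism of $M$ (\cite{kw}).
\end{itemize}

\noindent We also need the subadditivity of $\nu$.

\begin{lem}\label{l:sum} {\rm (\cite{ko})}
One has $\nu(M_1\#M_2)\le\nu(M_1)+\nu(M_2)$.
\end{lem}

\begin{pf}
In normal coordinates at a point, $g-|dx|^2=O(|x|^2)$. Hence the metric $|dx|^2+\beta(|x|/\delta)(g-|dx|^2)$ has curvature bounded independently of $\delta$. It is flat for $|x|\le\delta$, and its energy is at most $\W(g)+C\delta^4$. A punctured flat ball is conformal to a round half cylinder. After this modification on both manifolds, we can thus glue the two conformal structures along a cylinder without adding energy.
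\end{pf}

\section{Surgery along tori}\label{s:surg}

This section is devoted to the following result.

\begin{pro}\label{p:surg}
If $M\sim M'$, then $\nu(M)=\nu(M')$.
\end{pro}

\noindent The first three subsections prepare, in order, the piece to be inserted, the metric near the torus, and the caps for the new ends.

\subsection{Hyperbolic manifolds with a prescribed cusp}

\begin{lem}\label{l:hyp}
There is a lattice $\Lambda_0\subset\R^2$ with the following property. Let $T=\R^2/\Lambda$, where $\Lambda$ is a lattice contained in $\mathbb{Q}\Lambda_0$, and let $\rho>0$. Then there is a link $L\subset T\times(0,1)$ whose complement $N$ has a complete hyperbolic metric of finite volume, in which the end corresponding to $T\times\{1\}$ has a neighborhood isometric to the cusp $T\times[\rho,\infty)$.
\end{lem}

\begin{pf}
The complement of the Hopf link is $\T^2\times(0,1)$. By (F1) there is therefore a knot $L_0\subset\T^2\times(0,1)$ whose complement $N_0$ is hyperbolic of finite volume. The end corresponding to $\T^2\times\{1\}$ contains a cusp $(\R^2/\Lambda_0)\times[1,\infty)$, and this defines $\Lambda_0$. The inclusion of this cusp identifies $\Lambda_0$ with $\pi_1(\T^2\times(0,1))$.

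Choose an integer $j\ge1/\rho$ with $j\Lambda\subset\Lambda_0$, and take the finite covering of $\T^2\times(0,1)$ associated with the subgroup $j\Lambda$. Let $L$ and $N$ be the preimages of $L_0$ and $N_0$. Then $N$ is hyperbolic of finite volume, and the above cusp lifts to $(\R^2/j\Lambda)\times[1,\infty)$. The dilation by $1/j$, which is an isometry of the upper half space, maps it onto $T\times[1/j,\infty)$.
\end{pf}

\noindent We call a flat torus {\em admissible} if it is isometric to one of the tori in the lemma. Any basis of $\R^2$ can be approximated by a basis in $\mathbb{Q}\Lambda_0$. Hence every flat metric on a torus is a smooth limit of admissible ones.

\subsection{Flattening the metric near a torus}

\begin{lem}\label{l:flat}
Let $T\subset M$ be an embedded torus with trivial normal bundle, let $g$ be a metric on $M$, and let $\e>0$. Then there are a metric $g'$ on $M$ with $\W(g')\le\W(g)+\e$ and a tubular neighborhood $T\times D_{2\rho}$ of $T$ on which
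$$
 g'=g_T+dr^2+r^2d\theta^2,
$$
where $g_T$ is flat and admissible.
\end{lem}

\begin{pf}
By the uniformization theorem, after a conformal change of $g$ we can assume that the induced metric $g_1$ on $T$ is flat. An orthonormal frame of the normal bundle and the normal exponential map identify a neighborhood of $T$ with $T\times D_{r_0}$. There we write
$$
 g=g_0+h,\qquad\qquad g_0=g_1+dr^2+r^2d\theta^2.
$$
The smooth tensor $h$ vanishes at the points of $T$. Denoting by $\partial$ the derivatives in Euclidean coordinates for $g_0$, we thus have
\begin{equation}\label{eq:h}
 |h|\le Cr,\qquad\qquad|\partial h|+|\partial^2h|\le C.
\end{equation}
For $\delta>0$ small let $\eta=\beta(\log r/\log\delta)$. Then $\eta=1$ for $r\le\delta^2$ and $\eta=0$ for $r\ge\delta$, while
\begin{equation}\label{eq:eta}
 |\partial\eta|+r|\partial^2\eta|\le\frac C{r|\log\delta|}.
\end{equation}
Set $g_\delta=g-\eta h$. This metric equals $g_0$ for $r\le\delta^2$ and equals $g$ for $r\ge\delta$. On $\{\delta^2\le r\le\delta\}$, formulas \eqref{eq:h} and \eqref{eq:eta} give
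$$
 |g_\delta-g_0|\le C\delta,\qquad|\partial g_\delta|\le C,\qquad
 |\partial^2g_\delta|\le C+\frac C{r|\log\delta|}.
$$
Consequently
$$
 \int_{\{r\le\delta\}}|Rm_{g_\delta}|^2dV_{g_\delta}\le
 C\int_{\delta^2}^\delta\left(1+\frac1{r^2|\log\delta|^2}\right)r\,dr
 \le\frac C{|\log\delta|}.
$$
We fix $\delta$ so that $\W(g_\delta)\le\W(g)+\e/2$, and we set $\rho=\delta^2/4$. If $g_T$ is an admissible metric close enough to $g_1$, then
$$
 g'=g_\delta+\Big(1-\beta\Big(\frac r{2\rho}\Big)\Big)(g_T-g_1)
$$
is as close as we wish to $g_\delta$ in $C^2$, and it has the required properties.
\end{pf}

\subsection{Closing the ends}

\begin{lem}\label{l:cap}
Let $(T,g_T)$ be a flat torus, let $r_0>0$, and let $\varphi:\T^2\times\partial D_1\to T\times S^1\times\{r_0+1\}$ be any diffeomorphism. For every $\e>0$ the manifold
$$
 \big(T\times S^1\times[r_0,r_0+1]\big)\cup_\varphi\big(\T^2\times D_1\big)
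$$
has a metric which equals $g_T+dr^2+r^2d\theta^2$ near $\{r=r_0\}$ and satisfies $\int|Rm|^2dV\le\e$.
\end{lem}

\begin{pf}
By (F3) we can assume that $\varphi$ is linear. The length of the collar does not affect the diffeomorphism type, so we may stretch it at will. The metric is built from three pieces.

{\em The inner piece.} Fix a smooth positive function $F$ on $(0,\infty)$ with $F(s)=s$ for $s\le1$ and $F$ constant for $s\ge2$. For $b>r_0$ consider
$$
 g_T+dr^2+b^2F(r/b)^2d\theta^2,\qquad\qquad r_0\le r\le3b.
$$
This metric is flat outside $\{b\le r\le2b\}$. That region has volume $O(b^2)$ and curvature $O(b^{-2})$. Hence $\int|Rm|^2=O(b^{-2})$, and we fix $b$ so that this is at most $\e/3$. Near $r=3b$ the metric is $dr^2+h_0$, with $h_0$ a translation invariant metric on $T\times S^1$.

{\em The cap.} Fix a flat metric $g_*$ on $\T^2$, and a metric $g_D$ on $D_1$ which is a rotationally symmetric cylinder near the boundary. On $\T^2\times D_1$ take $a^2g_*+g_D$. Its curvature does not depend on $a$, and its volume is $O(a^2)$. We fix $a$ so small that $\int|Rm|^2\le\e/3$. Since $\varphi$ is linear, it carries the boundary metric to a translation invariant metric $h_1$ on $T\times S^1$.

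{\em The connecting piece.} On $T\times S^1\times[0,3\ell]$ take
$$
 dt^2+\big(1-\beta(t/\ell)\big)h_0+\beta(t/\ell)h_1.
$$
In linear coordinates the coefficients depend only on $t/\ell$. Thus the curvature is $O(\ell^{-2})$ and the volume is $O(\ell)$, with constants depending on $h_0$ and $h_1$. For $\ell$ large, $\int|Rm|^2=O(\ell^{-3})$ is at most $\e/3$.

The three pieces are Riemannian products near the boundaries to be glued, so they fit together smoothly.
\end{pf}

\subsection{Invariance of $\nu$}

\begin{pfn}{Proposition \ref{p:surg}}
By symmetry, it is enough to prove that $\nu(M')\le\nu(M)$ when $M'$ is obtained from $M$ by one surgery along a torus $T$. Let $g$ be a metric on $M$ and let $\e>0$. Take $g'$, $g_T$ and $\rho$ from Lemma \ref{l:flat}. By the uniqueness of tubular neighborhoods, $M'$ is obtained by gluing $\T^2\times D_1$ to
$$
 M_\rho=M\setminus\{r<\rho\}.
$$
By \eqref{eq:cusp}, there is a metric $\hat g$ on $M_\rho$, conformal to $g'$, such that
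\begin{equation}\label{eq:match}
 \hat g=\frac{g_T+dr^2}{r^2}+d\theta^2\qquad\hbox{ for }\rho\le r\le2\rho.
\end{equation}

Let $L$ and $N$ be given by Lemma \ref{l:hyp}, with a cusp $T\times[\rho/2,\infty)$. Remove from $N$ the set $T\times(\rho,\infty)$, as well as small open cusps in all the other ends. What remains is a compact hyperbolic manifold $Z$, diffeomorphic to the complement in $T\times[0,1]$ of an open tubular neighborhood of $L$. The boundary component corresponding to $T\times\{1\}$ has the collar $T\times[\rho/2,\rho]$.

We give $Z\times S^1$ the product metric. On $T\times[\rho/2,\rho]\times S^1$ this is again the expression in \eqref{eq:match}. Therefore the two metrics define a smooth metric on
$$
 X=M_\rho\cup_{\{r=\rho\}}(Z\times S^1).
$$
Since $Z\times S^1$ is locally conformally flat and $g'$ is flat on $\{r<\rho\}$, the Weyl energy of $X$ equals $\W(g')$.

Let $m$ be the number of boundary components of $X$. One of them corresponds to $T\times\{0\}$, and the others to the components of $L$. Each is the product of $S^1$ with a cross section of a cusp of $N$. By \eqref{eq:cusp}, the conformal structure of $X$ continues across it as that of a metric $g_{T'}+dr^2+r^2d\theta^2$, $r\ge r_0$, where $T'$ is a flat torus. By Lemma \ref{l:cap} we can therefore fill each boundary component with $\T^2\times D_1$, using any gluing map, and add at most $\e/m$ to the Weyl energy.

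We choose the gluing maps as follows. At the components coming from $L$ we put back the product of $S^1$ with the tubular neighborhood of $L$. This turns $Z\times S^1$ into $T\times[0,1]\times S^1$, so it turns $X$ into $M_\rho$ with a collar attached. The resulting manifold is diffeomorphic to $M_\rho$, and we fill its boundary by the map which defines $M'$.

We have obtained a conformal structure on $M'$ with energy at most $\W(g)+2\e$. Since $g$ and $\e$ are arbitrary, $\nu(M')\le\nu(M)$.
\end{pfn}

\section{Proof of Theorem \ref{th:main}}\label{s:main}

We first describe the equivalence classes of $\sim$, and then we exhibit in each class a manifold for which $\nu$ is known.

\subsection{Manifolds related by torus surgeries}

The next result is essentially contained in \cite{iw} and \cite{bs}.

\begin{pro}\label{p:top}
Let $M$ and $M'$ be closed connected four-manifolds with $\chi(M)=\chi(M')$. Suppose either that both are oriented and $\tau(M)=\tau(M')$, or that both are non-orientable and they are cobordant. Then $M\sim M'$.
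\end{pro}

\begin{pf}
For an integer $m$, let $M[m]$ be the connected sum of $M$ with $m$ copies of $S^2\times S^2$ if $m\ge0$, and with $|m|$ copies of $S^1\times S^3$ if $m<0$. Both summands have orientation reversing diffeomorphisms, so $M[m]$ is well defined, and
\begin{equation}\label{eq:chim}
 \chi(M[m])=\chi(M)+2m.
\end{equation}
Connected sums can be performed away from a given torus. Hence $M\sim M'$ implies $M[m]\sim M'[m]$.

Given an embedding of $S^1\times B^3$ in $M$ with core $\gamma$, we write $M_\gamma$ for the result of the ordinary surgery, which replaces $S^1\times B^3$ by $D_1\times S^2$.

\medskip

\noindent {\bf Step 1.} One has $M\sim M_\gamma[-1]$.

\medskip

\noindent Write $B^3=V\cup(I\times D_1)$, where $I\times D_1$ is a straight solid cylinder running through the ball and $V$ is the complementary solid torus. Then $\partial V=A\cup(I\times\partial D_1)$, where $A$ is the annulus obtained from $\partial B^3$ by removing the two discs $\partial I\times D_1$.

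Let $M^*$ be obtained from $M$ by replacing $S^1\times V$ with $D_1\times\partial V$, in the obvious way along the boundary $S^1\times\partial V$. This is a torus surgery. The manifold $M^*$ is the union of
$$
 \big(M\setminus(S^1\times B^3)\big)\cup(D_1\times A)
 \qquad\hbox{ and }\qquad
 (S^1\times I\times D_1)\cup(D_1\times I\times\partial D_1).
$$
The first set is $M_\gamma$ with the two four-balls $D_1\times\partial I\times D_1$ removed. The second is
$$
 I\times\big((S^1\times D_1)\cup(D_1\times\partial D_1)\big)=I\times S^3.
$$
So $M^*$ is obtained from $M_\gamma$ by attaching a tube $I\times S^3$ inside $D_1\times S^2$. The region of $M^*$ which replaces $S^1\times B^3$ is orientable, because it comes from gluing two orientable pieces along a connected boundary. Hence $M^*=M_\gamma\#(S^1\times S^3)$.

\medskip

\noindent {\bf Step 2.} One has $M[m][m']\sim M[m+m']$ for all integers $m,m'$, and $M_\gamma\sim M[1]$.

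\medskip

\noindent If $\gamma$ lies in a ball and has the trivial framing, then $M_\gamma=M[1]$. By Step 1, $M\sim M[1][-1]$. A pair of summands $S^2\times S^2$ and $S^1\times S^3$ can thus be cancelled, which is the first claim. For general $\gamma$, Step 1 now gives $M[1]\sim M_\gamma[-1][1]\sim M_\gamma$.

\medskip

\noindent {\bf Step 3.} Conclusion.

\medskip

\noindent By (F4), or by assumption, there is a connected cobordism from $M$ to $M'$, which is oriented in the first case. It has a handle decomposition without handles of index $0$ and $5$, in which the handles are attached in order of index (see \cite{mi}). Let $M''$ be the level between the handles of index $2$ and those of index $3$.

Each handle of index $1$ changes the level by a connected sum with $S^1\times S^3$. In the first case this holds because the cobordism is orientable. In the second it holds because, on a connected non-orientable manifold, the two ways of attaching such a handle give the same result. Each handle of index $2$ changes the level by a surgery along a circle. By Step 2 we conclude that $M''\sim M[m]$ for some integer $m$.

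Reversing the cobordism, we find in the same way that $M''\sim M'[m']$ for some $m'$. Since $\chi(M)=\chi(M')$, formula \eqref{eq:chim} gives $m=m'$. Therefore
$$
 M\sim M[m][-m]\sim M'[m][-m]\sim M'.
$$
\end{pf}

\subsection{The model manifolds}

\begin{pfn}{Theorem \ref{th:main}}
By \eqref{eq:sig}, we only need to show that $\nu(M)\le48\pi^2|\tau(M)|$. We first choose a manifold $M_0$ cobordant to $M$ which satisfies this bound.

If $M$ is orientable, we orient it so that $\tau(M)\ge0$. We let $M_0$ be the connected sum of $\tau(M)$ copies of $\CP^2$, or $S^4$ if $\tau(M)=0$. The Fubini--Study metric has $W^-=0$, so its energy is $48\pi^2$. By Lemma \ref{l:sum}, $\nu(M_0)\le48\pi^2\tau(M)$.

If $M$ is not orientable, let $\Sigma$ be the connected sum of three projective planes. This surface is cobordant to $\RP^2$ and has a metric of curvature $-1$. Thus $\RP^2\times\Sigma$ is locally conformally flat and cobordant to $\RP^2\times\RP^2$. By (F4), $M$ is cobordant to a connected sum $M_0$ of one or two copies of $\RP^4$ and one or two copies of $\RP^2\times\Sigma$. This manifold is non-orientable, and $\nu(M_0)=0$ by Lemma \ref{l:sum}.

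In both cases consider, for integers $a,b\ge0$,
$$
 M_{a,b}=M_0\;\#\;a(S^1\times S^3)\;\#\;bX_0,
$$
with $X_0$ as in (F2). The new summands are locally conformally flat, so $\nu(M_{a,b})\le\nu(M_0)$. By \eqref{eq:sig} they have zero signature, so they do not change the cobordism class. Moreover
$$
 \chi(M_{a,b})=\chi(M_0)-2a+24b.
$$
Since $\chi(M)-\chi(M_0)$ is even, we can choose $a$ and $b$ so that $\chi(M_{a,b})=\chi(M)$. Then $M\sim M_{a,b}$ by Proposition \ref{p:top}, and Proposition \ref{p:surg} yields
$$
 \nu(M)=\nu(M_{a,b})\le\nu(M_0)\le48\pi^2|\tau(M)|.
$$
\end{pfn}

\section{Applications to the $Q$-curvature}\label{s:Q}

To apply Theorem \ref{th:dm} we must also control the kernel of the Paneitz operator. We work with the conformally invariant form
$$
 q_g(u,v)=\int_M\Big(\Delta_gu\,\Delta_gv+\frac23R_g\langle\nabla u,\nabla v\rangle-2Ric_g(\nabla u,\nabla v)\Big)dV_g,\qquad u,v\in H^2(M).
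$$

\subsection{Removing the kernel}

\begin{lem}\label{l:ker}
Every non-empty $C^\infty$-open set $\mathcal U$ of metrics on $M$ contains a metric $g$ with $\ker P_g=\{constants\}$.
\end{lem}

\begin{pf}
Choose $g\in\mathcal U$ for which $\dim\ker P_g$ is minimal, and suppose that the kernel contains a non-constant function $u$.

Let $g_t$ be a smooth path with $g_0=g$ and $dV_{g_t}=dV_g$. We write $q=q_g$ and use dots for derivatives at $t=0$. By minimality, for small $t$ all eigenvalues of $P_{g_t}$ close to zero are equal to zero. The projection onto the kernel is thus smooth in $t$, and there is a smooth family $u_t\in\ker P_{g_t}$ with $u_0=u$. Differentiating $q_{g_t}(u_t,v)=0$ once, and then twice with $v=u$, we get
$$
 q(\dot u,v)=-\dot q(u,v),\qquad\qquad\ddot q(u,u)=2q(\dot u,\dot u).
$$
By ellipticity, the first identity bounds $\dot u$ in $H^2$ modulo $\ker P_g$. The second then gives
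\begin{equation}\label{eq:second}
 |\ddot q(u,u)|\le C\sup_{\|v\|_{H^2}=1}|\dot q(u,v)|^2,
\end{equation}
with $C$ depending only on $g$. We construct paths for which \eqref{eq:second} fails.

Multiplying all the metrics in $\mathcal U$ by a fixed conformal factor, we can assume that $|\nabla u|=1$ near some point. There we have coordinates $(s,x)$ in which $u=s$ and $g=ds^2+\gamma$, where $\gamma$ is a family of metrics on the slices $\{s=const\}$. For any metric of this form, let $K=\frac12\gamma^{-1}\partial_s\gamma$ and $H=\tr K$. Then $\Delta v=\partial_s^2v+H\partial_sv+\Delta_\gamma v$, and the Gauss, Codazzi and Riccati equations give
\begin{equation}\label{eq:gauss}
 \begin{gathered}
 R=R_\gamma-2\partial_sH-H^2-\tr K^2,\\
 Ric_{ss}=-\partial_sH-\tr K^2,\qquad Ric_{si}=\nabla_jK^j_i-\partial_iH.
 \end{gathered}
\end{equation}
Fix a field $S_0\not\equiv0$ of $\gamma$-symmetric, trace-free endomorphisms of the slices, with compact support in the chart. For $\lambda$ large set
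$$
 S=\cos(\lambda s)S_0,\qquad\gamma_t=\gamma(e^{tS}\cdot,\cdot),\qquad g_t=ds^2+\gamma_t.
$$
The volume form and $H$ do not depend on $t$, and $K_t=e^{-tS}Ke^{tS}+\frac12e^{-tS}\partial_se^{tS}$.

By \eqref{eq:gauss}, the integrand of $q_{g_t}(u,u)$ equals $\frac23R_{\gamma_t}+\frac43\tr K_t^2$ plus terms independent of $t$. The term $R_{\gamma_t}$ contains no derivative in $s$. Moreover $\dot K=\frac12\partial_sS+O(1)$ and $\ddot K=O(\lambda)$. Therefore
$$
 \ddot q(u,u)=\frac23\int_M|\partial_sS|^2dV_g+O(\lambda)=\frac{\lambda^2}3\int_M|S_0|^2dV_g+O(\lambda).
$$
On the other hand, again by \eqref{eq:gauss}, in the integrand of $\dot q(u,v)$ the tensor $S$ is differentiated at most once in $s$. The terms in which this happens contain only first derivatives of $v$. Integrating them by parts in $s$, we find $|\dot q(u,v)|\le C\|v\|_{H^2}$ with $C$ independent of $\lambda$. For $\lambda$ large this contradicts \eqref{eq:second}.
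\end{pf}

\subsection{The range of $k_P$}

\begin{pfn}{Theorem \ref{th:range}}
The first statement follows from \eqref{eq:gb} and \eqref{eq:sig}. Let $\kappa<\kappa(M)$. By Theorem \ref{th:main} and Lemma \ref{l:ker}, there is a metric $g$ with $k_P(g)>\kappa$ and $\ker P_g=\{constants\}$. We now lower $k_P$ to the value $\kappa$ without creating a kernel.

In a chart let $\xi=dx^1$. Let $a\not\equiv0$ be a compactly supported, trace-free symmetric tensor with $a(\xi^\sharp,\cdot)=0$, and set
$$
 g_{t,\lambda}=g+t\lambda^{-2}\cos(\lambda x^1)\,a.
$$
As $\lambda\to\infty$, uniformly for bounded $t$, we have $g_{t,\lambda}\to g$ in $C^1$ and
$$
 W_{g_{t,\lambda}}=W_g+t\cos(\lambda x^1)\,W_1+O(\lambda^{-1}).
$$
Here $W_1$ is, up to a non-zero constant, the Weyl part of the Kulkarni--Nomizu product of $\xi\otimes\xi$ and $a$. This Weyl part is the Kulkarni--Nomizu product of $\xi\otimes\xi-\frac12|\xi|^2g$ and $a$, so $W_1\not\equiv0$. It follows that
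$$
 \lim_{\lambda\to\infty}k_P(g_{t,\lambda})=k_P(g)-\frac{t^2}{16}\int_M|W_1|^2dV_g.
$$
Fix $t_0$ for which the right-hand side is less than $\kappa$. By continuity, for every large $\lambda$ there is $t\in(0,t_0)$ with $k_P(g_{t,\lambda})=\kappa$.

Second derivatives of the metric enter $q_g$ linearly, and only in the terms containing first derivatives of $u$ and $v$. After one integration by parts we see that $q_g$, as a bounded form on $H^2(M)/\R$, depends continuously on $g$ in the $C^1$ topology. The kernel of $P_g$ is trivial exactly when this form defines an isomorphism onto the dual space, and that is an open condition. Hence $\ker P_{g_{t,\lambda}}=\{constants\}$ for $\lambda$ large.

The last statement follows from Theorem \ref{th:dm}, after normalizing the volume.
\end{pfn}

\subsection{Prescribed $Q$-curvature}

\begin{pfn}{Theorem \ref{th:kw}}
If $Q_g=f\ge0$ and $f\not\equiv0$, then $\kappa(M)\ge k_P(g)>0$. This proves that the condition is necessary.

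For the converse we follow the scheme of \cite{kw}. By assumption $f$ takes a value $c$ such that either $c<0$, or $c>0$ and $\kappa(M)>0$. If $f$ is not constant, we can take $\min f<c<\max f$. By Theorem \ref{th:range}, applied with $\kappa$ of the same sign as $c$, and by scaling, there is a metric $g$ with $Q_g\equiv c$ and $\ker P_g=\{constants\}$. This settles the case of constant $f$, so assume that $f$ is not constant.

We claim that there are arbitrarily small $w\in C^\infty(M)$ for which $\tilde g=e^{2w}g$ has $P_{\tilde g}-8Q_{\tilde g}$ invertible. By \eqref{eq:conf},
$$
 e^{4w}\left(P_{\tilde g}-8Q_{\tilde g}\right)=P_g-8c-V,\qquad\qquad V=4P_gw,
$$
and $V$ ranges over all smooth functions of mean zero. In a given neighborhood of $0$, choose $V_0$ for which the kernel of $P_g-8c-V_0$ has minimal dimension. Suppose this kernel contains a function $\phi\ne0$. As in the proof of Lemma \ref{l:ker}, $\phi$ extends to a smooth family in the kernel of $P_g-8c-V_0-tV$. Differentiating, we get $\int_MV\phi^2dV_g=0$ for every $V$ of mean zero. Hence $\phi$ is constant, and then $V_0\equiv-8c$. This is impossible, since $V_0$ has mean zero and $c\neq0$. The claim follows.

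Fix such a $\tilde g$, with $w$ so small that $\min f<Q_{\tilde g}<\max f$. The map
$$
 H^4(M)\to L^2(M),\qquad u\mapsto\frac12e^{-4u}\left(P_{\tilde g}u+2Q_{\tilde g}\right)
$$
is smooth, and its differential at $0$ is the isomorphism $\frac12(P_{\tilde g}-8Q_{\tilde g})$. Its image therefore contains an $L^2$ neighborhood of $Q_{\tilde g}$. By (F5) it contains $f\circ\psi$ for some diffeomorphism $\psi$. The corresponding function $u$ is smooth by elliptic regularity, and the metric $(\psi^{-1})^*(e^{2u}\tilde g)$ has $Q$-curvature $f$.
\end{pfn}

\end{document}
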